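\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbf R}
\newcommand{\cS}{\mathcal S}

\title[Decomposition of unstable toric surfaces]{On the finiteness and analyticity of the Harder--Narasimhan decomposition of a toric surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Donaldson conjectured that the moment polygon of an unstable toric surface breaks into finitely many pieces, each either stable or collapsing. Sz\'ekelyhidi's optimal destabilizing function provides a canonical decomposition, whose finiteness was known under the assumption that this function is piecewise linear. We prove a finiteness theorem with no such assumption. For every convex polygon, the optimal destabilizer has finitely many two-dimensional domains of linearity, all semistable. The rest of the polygon consists of finitely many bands, on which the destabilizer is ruled and real analytic. The number of pieces is bounded in terms of the number of edges alone. When the optimal density is nonnegative, the polygon splits further into stable polygons and foliated quadrilaterals, and near a K-semistable class the destabilizer is piecewise linear. The proof adapts the analysis of rays used by McCann, O'Brien and Rankin for the monopolist's free boundary.
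\end{abstract}
\maketitle

\section{Introduction}

An unstable vector bundle has a canonical filtration with finitely many semistable quotients. A basic question in K-stability asks whether a polarized manifold with no canonical K\"ahler metric decomposes in a similar way. Donaldson \cite{D02} made the question precise for toric surfaces, where it becomes a problem about convex functions on a polygon.

Let $P\subset\R^2$ be a compact convex polygon with $N$ edges and interior $P^\circ$. Let $\sigma$ be a measure on $\partial P$ which is a positive constant multiple of length on each edge. Moment polygons with their lattice measures are the main examples. Sz\'ekelyhidi \cite[Theorem 4 and Definition 9]{Sz} showed there is a unique concave function $B$, the \emph{optimal density}, for which $\mu:=\sigma-B\,dy$ satisfies
\begin{equation}\label{EL}
\mu(f)\ge0\quad\text{for all convex }f,\qquad \mu(B)=0 .
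\end{equation}
Here functions are continuous away from the vertices, square integrable and $\sigma$-integrable. Equivalently, $B$ maximizes
\[
\int_{\partial P}B\,d\sigma-\frac12\int_PB^2\,dy
\]
among concave functions. With $\hat S:=\sigma(\partial P)/|P|$, the convex function $\hat S-B$ is the \emph{optimal destabilizer}. It vanishes exactly when $P$ is K-semistable. Its $L^2$ norm is the best value toric degenerations give in Donaldson's lower bound for the Calabi functional \cite{D05}; see Hisamoto \cite{H} for recent work on that bound. If the Calabi flow exists for all time, its scalar curvature tends to $B$ in $L^2$ \cite[Theorem 16]{Sz}.

The function $B$ divides $P$ into convex sets. Call an affine function $T\ge B$ a \emph{support} if $T=B$ somewhere in $P^\circ$, and call $\{T=B\}$ its \emph{leaf}. A two-dimensional leaf is a \emph{cell}. A convex set $Q$ on which $B$ is affine is \emph{semistable} if $\mu|_Q$ is nonnegative on continuous convex functions, and \emph{stable} if in addition it vanishes only on the affine ones.

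In the picture proposed by Donaldson \cite[\S7]{D02} and developed in \cite[\S4]{Sz} and \cite{Se}, an unstable polygon has finitely many pieces. Some are stable and should carry complete extremal metrics. The others are foliated by segments, and a circle fibration should collapse over them. Sz\'ekelyhidi proved that the leaves give a finite semistable decomposition \emph{if} $B$ is piecewise linear \cite[Theorem 13]{Sz}. The same hypothesis appears in the recent work of Li, Sheng and Yao \cite[Theorem 43]{LSY}. Without it, we know of no earlier result which prevents the cells from accumulating, or the one-dimensional leaves from forming a Cantor family. Related results concern the semistable case \cite{D02,WZ}, the stability of quadrilaterals \cite{Le,ACG,Se}, and Ding stability, for which the optimal destabilizer is explicit \cite{Y}.

Our approach comes from the monopolist's problem of Rochet and Chon\'e \cite{RC}, another quadratic maximization under a convexity constraint. McCann, Rankin and Zhang \cite{MRZ} wrote its Euler--Lagrange equation as a balance law on each segment of the ruled region. McCann, O'Brien and Rankin used this law to gain two derivatives for the ruled part of the solution \cite[Proposition 2.5]{MOR}. They then showed that singular free boundary points occur only at local maxima of the length of the segments, and are discrete \cite[Lemma 3.6 and Theorem 3.7]{MOR}; see also Chen, Figalli and Zhang \cite{CFZ}. We follow the same two steps. The balance law improves a measurable family of segments to an analytic one, and degenerations along an edge are confined to a single maximum. Our problem has no elliptic region, so two quartic polynomials replace the blow-up theory of the obstacle problem.

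\subsection{Statement of main results}

A \emph{chord} is a segment which meets $P^\circ$ and has both ends on $\partial P$. The chord $\{\ell=0\}$, with $\ell$ affine, is \emph{neutral} if $\mu(\ell_+)=0$. A segment is \emph{flat} if $B$ is affine on it. A \emph{band} is a connected open set, disjoint from the cells, which is foliated by a one-parameter family of flat segments. It is \emph{long} if these join two fixed edges, and \emph{short} if they run from one edge to an arc in $\{B<0\}$. We write $C(N)$ for constants depending only on $N$.

\begin{theorem}[Main results]\label{main}
Let $B$ be the optimal density of $(P,\sigma)$. Then
\begin{enumerate}
\item (Finite decomposition) there are at most $C(N)$ cells, each of them semistable, and $P$ is the union of these cells and the closures of at most $C(N)$ disjoint long or short bands;
\item (Piecewise analyticity) on each of these bands, $B$ and the foliation are real analytic;
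\item (Free boundary) the points of $P$ which lie neither in a band nor in the interior of a cell form finitely many segments and real analytic open arcs, together with their endpoints, and the arcs lie in $\{B<0\}$;
\item (Nonnegative density gives stable pieces) if $B\ge0$, then at most $C(N)$ neutral chords cut $P$ into polygons, each of which is either stable or a quadrilateral foliated by neutral chords.
\end{enumerate}
\end{theorem}

Assertions (1)--(3) follow from Propositions \ref{fewshort}, \ref{fewcells}, \ref{long} and \ref{tips}, and (4) is proved in \S\ref{nonneg}. No sign condition on $B$ is needed for (1)--(3). Much of the work is due to the region $\{B<0\}$, where leaves may end on a curved free boundary inside $P$.

\begin{corollary}[Piecewise linearity near semistable classes]\label{cor}
On a smooth projective toric surface, every K\"ahler class with K-semistable moment polygon has a neighbourhood in which the optimal destabilizer is piecewise linear. For these classes, the cells form the decomposition into semistable polygons predicted by \cite[Conjecture 10]{Sz}.
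\end{corollary}

\begin{proof}
Varying the class translates the edges and keeps their weights. By Proposition \ref{nobands}, nearby classes have no bands. Now apply Theorem \ref{main}(1).
\end{proof}

\begin{remark}[Scope]
The bands take the place of the collapsing parallelograms of \cite{D02} and trapezia of \cite{Sz}. We do not assert that they are absent in general. We refine semistable cells into stable pieces only when $B\ge0$, and we do not construct metrics on the pieces.
\end{remark}

\section{The leaves of the optimal density}

\subsection{Localization to the leaves}

Two segments \emph{cross} if their relative interiors meet in exactly one point. A nonnegative affine function on a segment which vanishes at a relative interior point vanishes identically. Hence
\begin{equation}\label{absorb}
\text{a leaf meeting the relative interior of a flat segment contains that segment.}
\end{equation}
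In particular, two flat chords which cross lie in a common cell. A \emph{long ray} is a chord which is a leaf or a side of a cell. A \emph{short ray} is a one-dimensional leaf with exactly one end on $\partial P$. That end is its \emph{foot} and the other is its \emph{tip}. By \eqref{absorb}, no flat segment crosses a ray.

We need a preliminary bound, for which we claim no novelty; compare the discussion of concave extensions of $B$ in \cite{LSY}.

\begin{lemma}[Bounded slope]\label{lip}
Let $M_0=\sup B$, and suppose $\sigma$ is at least $c$ times length. Then $B$ is Lipschitz with constant $M=M_0^2/c$.
\end{lemma}

\begin{proof}
Concavity and $\mu(1)=0$ give $0<M_0<\infty$. Extend $B$ upper semicontinuously to the vertices. For a unit vector $e$, set
\[
\hat B(y)=\sup\{B(y+he)-Mh \mid h\ge0,\ y+he\in P\}.
\]
This function is concave and upper semicontinuous, with $B\le\hat B\le M_0$. It is therefore continuous away from the vertices \cite[Theorem 10.2]{Ro}, and \eqref{EL} gives $\mu(D)\le0$ for $D=\hat B-B$.

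On each chord of direction $e$, the function $D$ is nonincreasing. It is supported on an initial interval where $B$ has slope at least $M$, and over that interval $\int B_+\le M_0^2/2M=c/2$. Let $d$ be the integral over $e^\perp$ of the initial values of $D$. Then $cd\le\int D\,d\sigma\le\int BD\le cd/2$. Thus $D=0$ in $P^\circ$ for every $e$, which proves the claim.
\end{proof}

The next lemma follows Sz\'ekelyhidi's use of the Cartier--Fell--Meyer theorem in \cite[\S4]{Sz}. It is the counterpart of the sweeping conditions of \cite{RC}.

\begin{lemma}[Localization]\label{loc}
There are a measurable set $G\subset P$, of full measure for both $\sigma$ and area, and probability measures $\pi_y$, with the following properties.
\begin{enumerate}
\item[(a)] Each $y\in G$ lies in exactly one leaf $L_y$, which contains a point of $G\cap\partial P$ where $B>0$. Thus $L_y$ is a cell or a ray. A point of $G\cap\partial P$ is neither a vertex nor a strict maximum of $B$ on its edge, and $B|_{\partial P}$ is differentiable there.
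\item[(b)] We have $\mu=\int(\pi_y-\delta_y)B_+\,dy$. For a.e.\ $y$ with $B(y)>0$, the measure $\pi_y$ has barycentre $y$ and is carried by $L_y\cap(\partial P\cup\{B<0\})$. Any given $\sigma$-null subset of $\partial P$ is $\pi_y$-null for a.e.\ such $y$.
\item[(c)] The restriction of $\mu$ to the union of the leaves of a Borel family of supports is nonnegative on convex functions, and so vanishes on affine functions.
\end{enumerate}
\end{lemma}

\begin{proof}
The theorem of \cite{CFM} concerns finite positive measures $\omega_0,\omega_1$ on a compact convex set, with $\omega_0(f)\le\omega_1(f)$ for all continuous convex $f$. It states that $\omega_1=\int\pi_y\,d\omega_0(y)$ for probability measures $\pi_y$ with barycentre $y$. Apply it to $\omega_0=B_+\,dy$ and $\omega_1=\sigma+B_-\,dy$. If $T_y$ is the tangent plane at $y$, then $\int\pi_y(T_y-B)\,d\omega_0=-\mu(B)=0$. This gives (b).

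Let $G_0$ consist of the interior points where $B$ is differentiable and the boundary points described in the last sentence of (a). Each point of $G_0$ lies in at most one leaf. Indeed, two distinct supports at such a boundary point would agree along its edge, so one would exceed the other throughout $P^\circ$, which is impossible.

Let $G$ be the set of points of $G_0$ lying in a leaf which meets $G_0\cap\partial P\cap\{B>0\}$. For $\omega_0$-a.e.\ $y$ we have $\pi_y(G_0)=1$ and $\pi_y(B)=B(y)>0$. By (b), $y\in G$ and $\pi_y(G)=1$. So $G$ carries $\omega_0$ and $\omega_1$. Since $\{B=0\}$ has zero area, (a) follows.

For a family $\mathcal A$ of supports, the restriction in (c) is therefore $\int_{T_y\in\mathcal A}(\pi_y-\delta_y)\,d\omega_0$. Jensen's inequality completes the proof.
\end{proof}

In particular, every cell is semistable. Since no leaf crosses a long ray, (c) also applies to either side of a long ray, and to the region between two of them.

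\subsection{Cells resting on one or two edges}

A cell is \emph{level} on an edge $E$ if it meets $E$ in a segment of positive length on which $B$ is constant. This segment is then the set $M_E$ where $B|_E$ is maximal. By Lemma \ref{loc}(a), at most one cell is level on $E$.

We use area-preserving affine coordinates $(x,r)$ with $E\subset\{r=0\}$, $P\subset\{r\ge0\}$ and $\sigma=c_0\,dx$ on $E$. We identify $s$ with the point $(s,0)$, and write the support of the cell under study as $A=\alpha+\alpha_1x+\alpha_2r$.

Two calculations will be used repeatedly. First, the region between two lines $x=s_i+a_ir$, with $s_1<s_2$, is parametrized by
\begin{equation}\label{pencil}
x=s_1+a_1r+(s-s_1)m(r),\qquad m(r)=1+\frac{a_2-a_1}{s_2-s_1}\,r .
\end{equation}
The Jacobian is $m$, and $A=A_1(r)+\alpha_1(s-s_1)m(r)$, where $A_1$ is the restriction of $A$ to the first line.

Second, on the positive quadrant let
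\[
\mu^\circ=c_0\,dx|_{r=0}+c_1\,dr|_{x=0}-A\,dx\,dr .
\]
Put $\ell=st-tx-sr$ and $p=st$, and let $\Delta(s,t)$ be the triangle $\{\ell\ge0\}$. Then
\begin{equation}\label{triangle}
\mu^\circ(\ell1_{\Delta(s,t)})=\frac p2(c_0s+c_1t)-\frac{p^2}{24}(4\alpha+\alpha_1s+\alpha_2t).
\end{equation}
Polynomials of this kind, and their critical points at sides of zero weight, appear in Sektnan's work \cite{Se}. Quartics attached to the lines tangent to a conic govern the stability of quadrilaterals in \cite{Le,ACG}.

\begin{lemma}[A quadrilateral cell excludes other rays]\label{two}
Suppose a cell $Q$ is a quadrilateral with two opposite sides on edges $E,E'$, and its other sides are long rays. If $Q$ is level on neither edge, then no third long ray joins $E$ to $E'$.
\end{lemma}

\begin{proof}
Suppose first that the edges are parallel. In the coordinates \eqref{pencil}, the $s$-marginal of $m\,\mu|_Q$ has an affine density with slope $-\alpha_1\int m^3dr$. It annihilates $1$ and $s-s_1$, since $m$ and $(s-s_1)m$ are affine in $(x,r)$. So $\alpha_1=0$ and $Q$ is level, contrary to hypothesis.

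We may thus put $E'$ on $\{x=0\}$, with weight $c_1$ and with $P$ in the quadrant. Then $\alpha_1\alpha_2\ne0$. The two rays bound triangles $\Delta_i=\Delta(s_i,t_i)$ with $s_1<s_2$ and $t_1<t_2$. The integrals $\lambda_0,\lambda_1,\lambda_2$ of $1,x,r$ against $\mu^\circ|_{\Delta_i}$ do not depend on $i$, because $\mu|_Q$ annihilates affine functions. By \eqref{triangle},
\[
W(s,t):=\mu^\circ(\ell1_{\Delta(s,t)})-\mu^\circ(\ell1_{\Delta_i})=sf(p)+tg(p)-pk(p),
\]
where
\[
f=\lambda_2+\frac{c_0p}2-\frac{\alpha_1p^2}{24},\qquad
g=\lambda_1+\frac{c_1p}2-\frac{\alpha_2p^2}{24},\qquad
k=\lambda_0+\frac{\alpha p}6 .
\]
Both $W$ and $DW$ vanish at $(s_i,t_i)$. On $[s_1,s_2]\times[t_1,t_2]$ we have $W=\mu|_Q(\ell_+)\ge0$. In the variables $(s,p)$,
\begin{equation}\label{square}
sW=fs^2-pks+pg,\qquad 4f\,sW=(2fs-pk)^2+pH(p),
\end{equation}
with $H:=4fg-pk^2$. Since $2fs-pk=\partial_s(sW)$, the quartic $H$ has a double root at each $p_i=s_it_i$. Hence
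\begin{equation}\label{quartic}
H(p)=\frac{\alpha_1\alpha_2}{144}(p-p_1)^2(p-p_2)^2 .
\end{equation}

Let $p=\rho s-\kappa$ be the line through the points $(s_i,p_i)$, so that $\rho>0$. Along it $t=\rho-\kappa/s$ is monotone, and $sW$ is a polynomial in $s$ of degree at most four with two double roots. Its leading term gives
\begin{equation}\label{conic}
sW=-\frac{\alpha_1\rho^2}{24}(s-s_1)^2(s-s_2)^2\qquad\text{along this line.}
\end{equation}
So $\alpha_1<0$, and by symmetry $\alpha_2<0$. Thus $4fg\ge H>0$ for all positive $p\ne p_1,p_2$.

Let $\bar A_i=A(s_i/2,t_i/2)$. The second derivative of $W$ at $(s_i,t_i)$ in the direction $(s_i,t_i)$ is $p_i(c_0s_i+c_1t_i-p_i\bar A_i)$, which must be nonnegative. Computing $\lambda_2$ on $\Delta_i$ then gives
\[
f(p_i)=t_i\Big(\frac{c_0s_i+c_1t_i}2-\frac{p_i\bar A_i}6\Big)>0 .
\]
Therefore $f>0$ on $(0,\infty)$, and \eqref{square} shows $W\ge0$ for all $s,t>0$.

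A third long ray $\{\ell=0\}$ would lie on one side of $Q$. Let $S$ be the region between it and $Q$. Since $B<A$ outside $Q$, Lemma \ref{loc}(c) gives the contradiction
\[
0=\mu(|\ell|1_S)=W(s,t)+\int_S(A-B)|\ell|>0 .\qedhere
\]
\end{proof}

\begin{lemma}[Cells resting on one edge are level]\label{one}
If $Q$ is a cell and $\sigma|_Q$ is carried by a single edge $E$, then $Q$ is level on $E$.
\end{lemma}

\begin{proof}
Since $\mu|_Q(A)=0$ and $A\not\equiv0$, we have $\sigma(Q)>0$. Write $Q\cap E=[s_1,s_2]$. By Lemma \ref{loc}(b), $Q$ is the convex hull of this segment and $Q\cap\{A\le0\}$. So $A\le0$ at every extreme point other than $s_1,s_2$. Since $\mu(Q)=0$, we have $A>0$ at one of these two.

Let $I_i=\{(s_i+a_ir,r)\mid 0\le r\le R_i\}$ be the second side of $Q$ at $s_i$, and let $z_i$ be its upper end. If there is no such side, put $R_i=0$ and $z_i=s_i$; this point is then a limit of other extreme points. In either case $A(z_i)\le0$. Thus $A\le0$ on $Q\setminus Q_0$, where $Q_0$ is the convex hull of $I_1\cup I_2$. Reflecting if necessary, assume $R_1\le R_2$, and assume $\alpha_1\le0$ if $R_1=R_2$.

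Suppose $R_i>0$ and $n(r)$ is affine and nonnegative on $[0,R_i]$. The function $(\varepsilon n(r)-|x-s_i-a_ir|)_+$ is convex on $Q$. Apply $\mu|_Q$, divide by $\varepsilon^2/2$ and let $\varepsilon\downarrow0$. Dominated convergence gives
\begin{equation}\label{side}
\cS_i(n):=c_0n(0)^2-\int_0^{R_i}A(s_i+a_ir,r)\,n(r)^2\,dr\ge0 .
\end{equation}

\emph{Step 1: $\alpha_1\le0$.} We may suppose $R_1<R_2$. After a shear and a translation, neither of which changes $\alpha_1$, we have $z_i=(0,R_i)$ and $0\le s_1<s_2$. Let $p=\rho s-\kappa$ take the value $p_i=s_iR_i$ at $s_i$. Then $\rho>0$ and $\kappa\ge0$. Put
\[
\ell_s=sp-px-s^2r,\qquad \Delta_s=\Delta(s,p/s),\qquad \Gamma(s)=\mu^\circ(\ell_s1_{\Delta_s}),
\]
with $c_1=0$. The function $\ell_s$ is quadratic in $s$, and the triangles $\Delta_s$ increase. By \eqref{triangle}, $\Gamma$ is a polynomial with $\Gamma''''=-\alpha_1\rho^2$. With dots denoting $s$-derivatives,
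\[
\Gamma'(s_i)=\mu^\circ(\dot\ell_{s_i}1_{\Delta_{s_i}}),\qquad
\Gamma''(s_i)=\mu^\circ(\ddot\ell\,1_{\Delta_{s_i}})+e_i .
\]
Here $e_i=\cS_i(\dot\ell_{s_i}|_{I_i})/p_i\ge0$ by \eqref{side}, except that $e_1=0$ when $R_1=0$.

Let $h=s_2-s_1$ and
\[
\phi:=\frac{\ell_{s_2}-\ell_{s_1}}h=\dot\ell_{s_1}+\frac h2\ddot\ell=\dot\ell_{s_2}-\frac h2\ddot\ell .
\]
The trapezoid rule for the quadratic $\Gamma''$, with its exact remainder, becomes
\[
\mu(\phi1_{Q_0})=\frac h2(e_1+e_2)+\frac{h^3\rho^2}{12}\alpha_1 .
\]
On $Q$ we have $\ell_{s_1}\le0\le\ell_{s_2}$, so $\phi\ge0$. Since $\phi$ is affine, the left side equals $\int_{Q\setminus Q_0}A\phi\le0$. Hence $\alpha_1\le0$.

\emph{Step 2: $\alpha_1=0$.} Now $A(s_1,0)>0$, so $R_1>0$ and $A_1(r)\le0$ for $r\ge R_1$. In the coordinates \eqref{pencil}, $Q$ contains $[s_1,s_2]\times[0,R_1]$, and $m\ge0$ on $Q$. Therefore
\[
0=\mu|_Q(m)\ge(s_2-s_1)\,\cS_1(m)-\alpha_1\iint_Q(s-s_1)m^3\,ds\,dr .
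\]
Both terms on the right are nonnegative, so $\alpha_1=0$.
\end{proof}

\section{Short rays and their free boundary}

\subsection{Regularity from the balance law}

Fix an edge $E$ and coordinates as above, and put $b(s)=B(s,0)$. Let $Y_E$ be the closure of the set of points of $E$ which are ends of flat chords. Remove $M_E\cup Y_E$ from the relative interior of $E$, and call the components of what remains \emph{short intervals}. The concave function $b$ is strictly monotone on each.

\begin{lemma}[Feet of short rays]\label{feet}
No cell meets a short interval. For $s\in G\cap E$, the leaf $L_s$ is a short ray if and only if $s$ lies in a short interval.
\end{lemma}

\begin{proof}
Let a cell contain a point $s$ of the relative interior of $E$. If it meets $\partial P\setminus E$, then $s\in Y_E$. Otherwise $s\in M_E$ by Lemma \ref{one}. This proves the first assertion and the ``if'' part of the second.

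Now let $L_s$ be a short ray. If $s\in M_E$, then $M_E$ has positive length by Lemma \ref{loc}(a). If $s\in Y_E$, take a limit of flat chords. Either way a flat segment joins $s$ to another point of $\partial P$. If this segment is a chord, it lies in a leaf, which must be $L_s$. If it lies in $E$, it lies in $L_s$ because $b$ is differentiable at $s$. Both are impossible.
\end{proof}

\begin{proposition}[Short rays gain regularity]\label{short}
Let $J=(s_0,s_1)$ be a short interval, oriented so that $b$ increases. There are flat segments
\[
I(s)=\{(s+a(s)r,r)\mid 0\le r\le R(s)\},\qquad s\in J,
\]
which equal $L_s$ for $s$ in a subset $J'\subset G\cap J$ of full measure. Here $a\in C^1(J)$, and $R$ is positive, locally Lipschitz and strictly increasing. Write $B=b(s)-\gamma(s)r$ on $I(s)$, and set $q=1+a'R$ and $\psi=\gamma R-b$. Then
\begin{enumerate}
\item[(a)] $q,b,\gamma,\psi$ are positive analytic functions of $R$, and $\psi$ has positive first and second derivatives in $R$;
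\item[(b)] $1+a'(u)R(s)>0$ for all $u,s\in J$, and this quantity is at least $q(s)$ when $u\le s$;
\item[(c)] $I(s)$ tends to a segment of positive height at each end of $J$;
\item[(d)] every leaf containing a point $s\in J$ lies on the line through $I(s)$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{The balance law.} Lemma \ref{feet} defines $a,R,\gamma$ on $G\cap J$. Rays do not cross, so $s+a(s)/k$ is nondecreasing on the set $\{R>1/k\}$. Thus $J$ is covered, up to a null set, by countably many compact sets on which $a$ is Lipschitz and $R$ is continuous. Let $a'$ be the approximate derivative. Since rays do not cross, $q\ge0$ almost everywhere.

Apply Lemma \ref{loc}(c) and the area formula to the rays over arbitrary Borel subsets of these compact sets, with test functions $1$ and $r$. For $s$ in a subset $J'$ of full measure, we obtain
\[
\int_0^R(b-\gamma r)(1+a'r)\,dr=c_0,\qquad \int_0^R(b-\gamma r)(1+a'r)\,r\,dr=0 .
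\]
With $\nu=1+4q+q^2$, the solution is
\begin{equation}\label{solve}
b=\frac{6c_0(1+3q)}{R\nu},\qquad
\gamma=\frac{12c_0(1+2q)}{R^2\nu},\qquad
\psi=\frac{6c_0(1+q)}{R\nu}.
\end{equation}
In particular $b>0$ on $J$, and
\begin{equation}\label{qeq}
\frac{c_0\gamma}{b^2}=\frac13+\frac{2q^3}{3(1+3q)^2}.
\end{equation}

\emph{The gain of regularity.} Since $B=-\psi<0$ at the tip, Lemma \ref{lip} shows that $L_s$ has length at least $b(s)/M$. Wherever $b$ is bounded below, $a$ is therefore bounded and $R$ is bounded below. Otherwise a sequence of rays would converge to a segment of $E$, and would cross a flat segment entering $P^\circ$ from a point of $G$ inside that segment.

Take $u<v$ in $J'$. Choose $r_0>0$ so small that $R>r_0$ on $J'\cap[u,v]$, and that $B>0$ on the closed trapezoid $U$ of height $r_0$ between $L_u$ and $L_v$. For a.e.\ $y\in U$, the part of $L_y$ below height $r_0$ lies in $U$. The measure $\pi_y$ charges this part, since its barycentre is $y$. By Lemma \ref{loc}(b) it charges $J'$. So the rays over $J'$ cover almost all of $U$. Comparing areas gives
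\[
a(v)-a(u)=\int_u^va'\,ds .
\]
Hence $a$ extends to a locally absolutely continuous function on $J$. So does $\gamma=(b-B(s+ar_0,r_0))/r_0$.

The right side of \eqref{qeq} is an increasing homeomorphism from $[0,\infty)$ to $[1/3,\infty)$. Thus $q$, then $R$, and then $a'=(q-1)/R$ extend continuously. It follows that $a\in C^1(J)$, that $\gamma$ is locally Lipschitz, and that every $I(s)$ is flat.

\emph{Integration.} Let $T$ be a support along $I(s)$. For small $r$, the function $u\mapsto(T-B)(u+a(u)r,r)$ is minimal at $u=s$. Hence $b'-\gamma'r=(1+a'r)\partial_xT$ almost everywhere, so $\gamma'=-a'b'$. With \eqref{solve} this yields
\[
\Big(\log\frac\gamma{b^2}\Big)'=-\frac{3(1+q)^2}{2(1+2q)}\,\frac{b'}b<0 .
\]
By \eqref{qeq}, $q$ is strictly decreasing. It is therefore positive on $J$, and locally Lipschitz. Combining the last identity with \eqref{solve} and \eqref{qeq} gives
\begin{equation}\label{integrals}
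\begin{gathered}
\frac{d\log b}{dq}=-\frac{4q^2}{(1+q)(1+3q)\nu},\\
\frac{d\log R}{dq}=-\frac{1+q^2}{(1+q)\nu},\qquad
\frac{d\log\psi}{dq}=-\frac2\nu .
\end{gathered}
\end{equation}
So $R$ increases strictly with $s$, and $q,b,\gamma,\psi$ are analytic in $R$. Moreover,
\[
\frac{d\psi}{dR}=\frac{2(1+q)\psi}{(1+q^2)R}>0,\qquad
\frac d{dq}\log\frac{d\psi}{dR}=\frac{2q}\nu-\frac{2q}{1+q^2}<0 .
\]
This proves (a).

By \eqref{integrals}, $(q-1)/R$ increases with $q$, so $a'$ decreases with $s$. This gives (b) for $u\le s$. For $u>s$, (b) follows from $R(s)<R(u)$ and $q(u)>0$.

The first expression in \eqref{integrals} is integrable on $(0,\infty)$, so $b$ is bounded below on all of $J$. Thus $a$ is bounded and concave, while $R$ is monotone and bounded below. This proves (c).

Finally, a flat segment entering $P^\circ$ from $s\in J$ in a direction other than that of $I(s)$ would cross a nearby ray $I(u)$ with $u\in J'$. This proves (d).
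\end{proof}

The relative interiors of the segments $I(s)$ form the \emph{short band over $J$}. Its free boundary is the arc of tips $z(s)=(s+a(s)R(s),R(s))$. By (b), the map $(s,r)\mapsto(s+a(s)r,r)$ is a $C^1$ diffeomorphism of $J\times(0,\sup R)$ onto its image. So, as in \cite{MRZ,MOR}, the foliation extends past the free boundary.

\subsection{Short bands are finite in number}

\begin{lemma}[Leaves through a tip]\label{partner}
In the setting of Proposition \ref{short}:
\begin{enumerate}
\item[(a)] for $s\in J$, no flat segment joins $z(s)$ to $s_0$, or to a point $w>s$ of $E$;
\item[(b)] for $s\in J'$, every neighbourhood of $z(s)$ contains a set of positive area of points $y\in G$ with $L_y\cap J=\emptyset$. Consequently some leaf contains both $z(s)$ and a point $w\in\partial P\setminus J$ with $B(w)\ge0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) For $u\in J'\cap(s,w)$, the ray $I(u)$ starts to the left of $w$ and passes to the right of $z(s)$. So it crosses $[w,z(s)]$.

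The segment $[s_0,z(s)]$ has slope $dx/dr=a_*:=a(s)+(s-s_0)/R(s)$. Integrating Proposition \ref{short}(b) gives
\[
a(s_0+)\le a_*-(s-s_0)q(s)/R(s)<a_* .
\]
Since $R(s_0+)>0$, this segment crosses $I(u)$ for $u\in J'$ near $s_0$.

(b) Consider $y=(u+a(u)r,r)\in G$ with $u\in J'$ and $R(u)<r<\sup R$. If $L_y$ contained a point $v\in J$, then Proposition \ref{short}(b) and (d) would give $v=u$. But $y\notin L_u$. This proves the first assertion. For the second, let $y\to z(s)\in P^\circ$, and pass to a limit of the supports and of the boundary points provided by Lemma \ref{loc}(a).
\end{proof}

\begin{proposition}[Bound on the number of short bands]\label{fewshort}
Each edge contains at most $6N+2$ short intervals.
\end{proposition}

\begin{proof}
Otherwise there are $3N+2$ of them on the same side of $M_E$. Between each two consecutive ones choose the end of a flat chord. Two flat chords starting on opposite sides of a short interval cannot cross, because a cell would then contain that interval.

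By concavity, $\partial P$ is covered by at most $3N$ segments, on each of which either $B\ge0$ or $B<0$. So two of our $3N+1$ chords, say $[y_0,w_0]$ and $[y_1,w_1]$, have their far ends $w_0,w_1$ in the same such segment. Let $J=(s_0,s_1)$ be one of the chosen intervals between $y_0$ and $y_1$. Then $s_0,s_1\in Y_E$.

Any flat chord starting at $y\in(y_0,s_0]$ either ends in $[w_0,w_1]$ or crosses $[y_0,w_0]$. In the latter case $[y,w_0]$ is flat. Taking a limit if necessary, we find a flat chord $C_0$ from $s_0$ to $[w_0,w_1]$. In the same way we find a flat chord $C_1$ from $s_1$ to $[w_0,w_1]$. Let $K$ be the convex hull of $C_0\cup C_1$, and fix $s\in J'$. By \eqref{absorb}, the tip $z(s)$ is interior to $K$.

Since $B(z(s))<0$ and $b>0$ on $J$, concavity rules out $B\ge0$ on $[w_0,w_1]$. So $B<0$ there. Take the leaf and the point $w$ from Lemma \ref{partner}(b). Either $w\in\{s_0,s_1\}$, or the segment $[z(s),w]$ meets the relative interior of $C_0$ or $C_1$. By \eqref{absorb}, the leaf contains $s_0$ or $s_1$ in both cases. This contradicts Lemma \ref{partner}(a).
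\end{proof}

\section{Finiteness and analyticity of the decomposition}

\subsection{Cells are finite in number}

\begin{proposition}[Bound on the number of cells]\label{fewcells}
There are at most $C(N)$ cells.
\end{proposition}

\begin{proof}
At most $N$ cells are level. By Lemma \ref{one}, each of the others has sides on two edges $E,E'$. For a fixed pair of edges these cells are linearly ordered. By Proposition \ref{fewshort}, it suffices to rule out four of them, $Q_1<Q_2<Q_3<Q_4$, with no short interval and no level cell between $Q_1$ and $Q_4$.

In that situation, every leaf $L_y$ between $Q_1$ and $Q_4$ is either a long ray joining $E$ to $E'$ or a cell with sides on both. Each such leaf $L$, and each $Q_i$, contains a chord $C_L$ from $E$ to $E'$ through its relative interior. By \eqref{absorb} and Lemma \ref{loc}(a), any other of these leaves lies on one side of $C_L$.

Let $Q$ be $Q_2$ or $Q_3$, and consider the arc of $\partial Q$ from $E$ to $E'$ which faces $Q_4$. Take $y,y'\in G\setminus Q$ near this arc, labelled so that $L=L_y$ equals or precedes $L_{y'}$. Let $T_L$ and $T_Q$ be the supports of $L$ and $Q$. The line $\{T_L=T_Q\}$ separates $Q$ from $L$, so it passes between $C_Q$ and $C_L$. The half-plane $\{T_L\le T_Q\}$ therefore contains $y$ and $y'$, and misses the interior of $Q$. By density, no segment between two points of the arc meets the interior of $Q$. So the arc is straight.

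The same holds on the side facing $Q_1$. Thus $Q_2$ and $Q_3$ are both quadrilaterals bounded by long rays, contrary to Lemma \ref{two}.
\end{proof}

\subsection{Analyticity on the bands}

The long rays joining two fixed edges are linearly ordered. Call two of them equivalent if no cell or short band lies between them. There are at most $C(N)$ classes. For each class with more than one element, let $\Omega$ be the union of the open regions between pairs of its rays.

\begin{proposition}[Long bands are analytic]\label{long}
Each such $\Omega$ is a long band, on which $B$ and the foliation are real analytic. These bands, the short bands and the interiors of the cells are disjoint, and cover almost all of $P$.
\end{proposition}

\begin{proof}
Between two equivalent rays, almost every point lies on a long ray, by Lemmas \ref{loc} and \ref{feet}. Taking limits, every point lies on a flat chord joining the two edges. These chords do not cross, since there is no cell between the rays. Let $s,t$ be affine coordinates of their ends $X,Y$, both increasing along the family. The chords are parametrized by $\tau=s+t$, and $s,t$ are Lipschitz in $\tau$.

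The Jacobian of $(\tau,\theta)\mapsto(1-\theta)X+\theta Y$ is
\[
j(\theta)=(1-\theta)w_0\dot s+\theta w_1\dot t\ge0,
\]
where $w_0=|\partial_sX\times(Y-X)|$ and $w_1=|\partial_tY\times(Y-X)|$ are positive analytic functions of $(s,t)$. On the chord, $B$ equals $b(\theta)=(1-\theta)b_0+\theta b_1$. The vector $\zeta=(s,t,b_0,b_1)$ is Lipschitz in $\tau$. For affine functions $n,\phi$ of $\theta$, define
\[
\cS_\zeta(n,\phi)=\frac{c_0}{w_0}n(0)\phi(0)+\frac{c_1}{w_1}n(1)\phi(1)-\int_0^1b\,n\phi\,d\theta ,
\]
where $c_0,c_1$ are the weights of the edges. Differentiating Lemma \ref{loc}(c) in $\tau$ gives the balance law
\begin{equation}\label{balance}
\cS_\zeta(j,\cdot)=0\qquad\text{for a.e. }\tau .
\end{equation}

The form $\cS_\zeta$ is never zero: if $\cS_\zeta(\theta,1-\theta)=-(b_0+b_1)/12$ vanishes, then $\cS_\zeta(1,1)>0$. By continuity it has rank one for every $\tau$, with a nonnegative null vector. A nonzero column of its adjugate matrix, normalized by $\dot s+\dot t=1$, therefore expresses $\dot s$, $\dot t$ and $j$ locally as analytic functions of $\zeta$. In particular they are locally Lipschitz. Differentiating $\cS_\zeta(j,j)=0$ and using \eqref{balance}, we find
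\begin{equation}\label{third}
j(0)^2\frac d{d\tau}\frac{c_0}{w_0}+j(1)^2\frac d{d\tau}\frac{c_1}{w_1}=\int_0^1\dot b\,j^2\,d\theta .
\end{equation}

Let $T$ be a support along the chord. Since $T-B$ is minimal there, for a.e.\ $\tau$ we have
\begin{equation}\label{develop}
\dot b(\theta)=DT\cdot\big((1-\theta)\dot X+\theta\dot Y\big).
\end{equation}
The component of $DT$ along the chord is determined by $\zeta$. The normal component contributes a term $\beta j(\theta)$, with $\beta$ independent of $\theta$. As $\int_0^1j^3>0$, equation \eqref{third} determines $\beta$ as an analytic function of $\zeta$. Thus $\zeta$ locally solves an analytic ordinary differential equation, and is analytic. Since $j>0$ for $0<\theta<1$, the foliation and $B$ are analytic in $\Omega$.

No two of these chords share an end. Indeed, if $\dot t=0$ on an interval, then \eqref{balance} gives $b_0=-b_1=6c_0/w_0$, which is constant there, so $B$ is affine on a triangle. Hence bands from different pairs of edges do not overlap. The remaining assertions follow from Lemmas \ref{loc}(a) and \ref{feet}.
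\end{proof}

We call the open sets in Proposition \ref{long} \emph{pieces}.

\begin{proposition}[The free boundary is piecewise analytic]\label{tips}
On a short interval $J$, the functions $a$ and $R$ are real analytic outside at most $C(N)$ points.
\end{proposition}

\begin{proof}
By Lemma \ref{partner}(b), each tip $z(s)$ with $s\in J'$ lies in the closure of another piece $\Omega$. By \eqref{absorb}, it is not in the relative interior of a flat segment. Hence either $\overline\Omega$ is a cell, or $\Omega$ is a short band and $z(s)$ lies on its closed arc of tips. Since $z$ is injective, we may discard the at most $C(N)$ values of $s\in J$ for which $z(s)$ is an endpoint of such an arc. For the other $s\in J'$, say that $s$ \emph{abuts} $\Omega$ if $z(s)\in\overline\Omega$.

Suppose $u<s<v$, where $u$ and $v$ abut $\Omega$ while $s$ abuts $\Omega'\ne\Omega$. Form a Jordan curve in $P^\circ$ by descending $I(u)$ to a small height, moving horizontally to $I(v)$, ascending it, and returning through $\Omega$. The ray $I(s)$ crosses this curve once, so $z(s)$ is inside it. But $\Omega'$ is connected, avoids the curve and reaches $\partial P$, so it is outside. This is a contradiction. Therefore at most $C(N)$ points divide $J$ into open intervals, on each of which all tips lie in one cell or on the open arc of tips of one other band.

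On such an interval,
\begin{equation}\label{match}
\Theta(z(s))+\psi(R(s))=0 .
\end{equation}
Here $\Theta$ is either the support of the cell, or $-\psi^*(r^*)$, where stars refer to the other band and its edge $E^*$. By Proposition \ref{short}(a), $\Theta$ is analytic, and $\partial_x\Theta$ vanishes either nowhere or identically. It could vanish identically in three ways, all impossible.
\begin{itemize}
\item If $\Theta$ is an affine function of $r$, then \eqref{match} contradicts the strict convexity of $\psi$.
\item If $E^*\ne E$ is parallel to $E$, then $r^*$ decreases as $r$ increases. So the left side of \eqref{match} is strictly increasing.
\item If $E^*=E$, then $z(s)=z^*(s^*)$ for some $s^*\ne s$. Lemma \ref{partner}(a) gives $s^*<s$. Then $b$ increases near $s^*$ as well, and the same lemma gives $s<s^*$.
\end{itemize}
The implicit function theorem now gives $s+aR=\xi(R)$ locally, with $\xi$ analytic. Differentiating yields $q=(\xi'(R)-a)R'$ almost everywhere. Since $q>0$ and $R$ is locally Lipschitz, $\xi'(R)-a$ never vanishes. Thus $(a,R)$ solves the analytic system
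\[
a'=\frac{q(R)-1}R,\qquad R'=\frac{q(R)}{\xi'(R)-a}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(1)--(3)]
Cut each short band along the exceptional segments of Proposition \ref{tips}. On the resulting bands, $B=b-\gamma r$ is analytic by Proposition \ref{short}(a). With Lemma \ref{loc}(c) and Propositions \ref{fewshort}, \ref{fewcells} and \ref{long}, this proves (1) and (2). The boundary of a band consists of segments and at most one arc of tips, on which $B=-\psi<0$. Two cells meet in at most a segment. This proves (3).
\end{proof}

\subsection{Nonnegative density gives stable pieces}\label{nonneg}

Suppose $B\ge0$. Then there are no short bands, and $\pi_y$ is carried by $\partial P$. Each cell is therefore the convex hull of its intersection with $\partial P$, and so is a polygon. The arguments of this subsection are close in spirit to Donaldson's reduction to functions with one crease \cite[\S5]{D02}.

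By Lemma \ref{loc}(b), a chord is neutral exactly when almost every $\pi_y$ is carried by one of its closed sides. Long rays are neutral, and the conclusion of Lemma \ref{loc}(c) holds on every polygon $S$ cut out by neutral chords. Neutral chords do not cross, because a point near a crossing is not in the convex hull of the boundary arc of its sector.

If $S$ is a side of a neutral chord, then $\sigma(S)=\int_SB$. With $c$ and $M_0$ as in Lemma \ref{lip}, its perimeter $l$ satisfies
\begin{equation}\label{iso}
\frac{cl}2\le M_0|S|\le\frac{M_0l^2}{4\pi}.
\end{equation}
So $|S|$ is bounded below, and the neutral chords form a compact family. In particular, the closure of each long band is a quadrilateral foliated by neutral chords.

\begin{proof}[Proof of Theorem \ref{main}(4)]
In each cell, cut along the first and last neutral chords joining each pair of edges. Let $Q$ be one of the resulting polygons.

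Suppose a neutral chord meets the interior of $Q$. Then $Q$ is the region between two neutral chords joining the same two edges. These do not share an end, for otherwise $\sigma|_Q$ would be carried by one edge $\{r=0\}$, giving $\mu|_Q(r)<0$. So the computations in Lemma \ref{two} apply to $Q$.

If the edges are parallel, the $s$-marginal of $m\,\mu|_Q$ vanishes, so all the chords \eqref{pencil} are neutral. Otherwise the third chord gives $H$ a third root, and \eqref{quartic} forces $\alpha_1\alpha_2=0$. By symmetry we may assume $\alpha_1=0$. Then \eqref{conic} provides a foliation of $Q$ by neutral chords.

Suppose instead that no neutral chord meets the interior of $Q$. Let $f$ be continuous and convex on $Q$, with $\mu|_Q(f)=0$. For a.e.\ $y\in Q$, the measure $\pi_y$ is carried by the set $F_y$ where $f$ agrees with its tangent plane at $y$. As for the leaves of $B$, almost every $F_y$ is therefore a chord or a polygon with vertices on $\partial P$.

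If $f$ is not affine, some such $F_y$, or one of its sides, is a chord meeting the interior of $Q$. No segment on which $f$ is affine crosses this chord. So it is neutral, a contradiction. Hence $Q$ is stable.
\end{proof}

\begin{proposition}[No bands near a K-semistable polygon]\label{nobands}
Let $P_k\to P$ be polygons with the same edge normals and weights as $P$. If the optimal density of $P$ is constant, then for large $k$ the decomposition of $P_k$ has no bands.
\end{proposition}

\begin{proof}
Let $B_k$ be the optimal density of $P_k$, with maximum at $y_k$. Integrating $B_k(y_k)\le2B_k((y+y_k)/2)-B_k(y)$ gives $\max B_k\le9\|B_k\|_{L^1}/|P_k|$. By \eqref{EL}, $\|B_k\|_{L^2}^2\le\sigma_k(\partial P_k)\max B_k$. So the maxima are bounded, and the $B_k$ are equi-Lipschitz by Lemma \ref{lip}. Every subsequential limit satisfies \eqref{EL}. Hence $B_k-\hat S\to0$ uniformly, where $\hat S>0$ is the optimal density of $P$. This excludes short bands for large $k$.

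A long band cannot join parallel edges. For such a band $w_0,w_1$ are constant, and $\dot b$ is a multiple of $j$ by \eqref{develop}. Then \eqref{third} gives $\dot b=0$, so $B_k$ would be affine on the band.

Suppose that for infinitely many $k$ a long band joins two fixed nonparallel edges. Use these edges as axes, so that $w_0=t$ and $w_1=s$, and choose a ray in the band. Equation \eqref{balance} reads
\[
c_0\dot s=\int_0^1bj(1-\theta)\,d\theta,\qquad c_1\dot t=\int_0^1bj\theta\,d\theta .
\]
Here $b\to\hat S$ uniformly, and $j$ is affine and nonnegative. So the two integrals are comparable, and $\dot s,\dot t$ are bounded away from zero. The left side of \eqref{third}, which equals $-\dot s\dot t(c_0\dot s+c_1\dot t)$, is then bounded away from zero as well.

By \eqref{iso}, a subsequence of the rays converges to a chord of $P$. Since the concave functions $B_k$ tend to a constant, the gradients of their supports along these rays tend to zero. By \eqref{develop}, the right side of \eqref{third} tends to zero, a contradiction.
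\end{proof}

\begin{thebibliography}{99}

\bibitem{ACG} V. Apostolov, D. M. J. Calderbank and P. Gauduchon, \emph{Ambitoric geometry II: extremal toric surfaces and Einstein 4-orbifolds}, Ann. Sci. \'Ec. Norm. Sup\'er. 48 (2015).

\bibitem{CFM} P. Cartier, J. M. G. Fell and P.-A. Meyer, \emph{Comparaison des mesures port\'ees par un ensemble convexe compact}, Bull. Soc. Math. France 92 (1964).

\bibitem{CFZ} S. Chen, A. Figalli and Y. R.-Y. Zhang, \emph{Global regularity and free boundary geometry in the planar Chon\'e--Rochet model}, arXiv:2603.21196.

\bibitem{D02} S. K. Donaldson, \emph{Scalar curvature and stability of toric varieties}, J. Differential Geom. 62 (2002), 289--349.

\bibitem{D05} S. K. Donaldson, \emph{Lower bounds on the Calabi functional}, J. Differential Geom. 70 (2005).

\bibitem{H} T. Hisamoto, \emph{Lower bound of the Calabi functional and non-Archimedean K-energy}, arXiv:2611.11938.

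\bibitem{Le} E. Legendre, \emph{Toric geometry of convex quadrilaterals}, J. Symplectic Geom. 9 (2011).

\bibitem{LSY} C. Li, L. Sheng and Y. Yao, \emph{K-unstable toric varieties and secondary polytopes}, arXiv:2610.05179.

\bibitem{MOR} R. J. McCann, L. D. O'Brien and C. Rankin, \emph{On the Hausdorff dimension and singularities of the monopolist's free boundary curve}, arXiv:2603.14100.

\bibitem{MRZ} R. J. McCann, C. Rankin and K. S. Zhang, \emph{The monopolist's free boundary problem in the plane}, preprint, 2024.

\bibitem{RC} J.-C. Rochet and P. Chon\'e, \emph{Ironing, sweeping, and multidimensional screening}, Econometrica 66 (1998).

\bibitem{Ro} R. T. Rockafellar, \emph{Convex Analysis}, Princeton University Press, 1970.

\bibitem{Se} L. M. Sektnan, \emph{An investigation of stability on certain toric surfaces}, arXiv:1610.09419.

\bibitem{Sz} G. Sz\'ekelyhidi, \emph{Optimal test-configurations for toric varieties}, J. Differential Geom. 80 (2008), 501--523.

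\bibitem{WZ} X.-J. Wang and B. Zhou, \emph{On the existence and nonexistence of extremal metrics on toric K\"ahler manifolds}, Adv. Math. 226 (2011).

\bibitem{Y} Y. Yao, \emph{Mabuchi solitons and relative Ding stability of toric Fano varieties}, arXiv:1701.04016.

\end{thebibliography}
\end{document}
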